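\documentclass[aps,prl,onecolumn,notitlepage,amsmath,amssymb]{revtex4}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand\bx{{\mathbf x}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\pf{\noindent\emph{Proof}. }
\newcommand\eop{\hfill$\square$\medskip}

\begin{document}

\title{Divergent Thermal Conductivity of Anharmonic Chains\\ with Momentum Conserving Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The unpinned harmonic chain with a noise conserving energy and momentum has infinite thermal conductivity. Whether this survives anharmonicity has remained open. We prove that it does for a class of interactions containing all confining polynomials, at any temperature, tension and noise strength. The Green-Kubo integral cut off at time $1/\lambda$ lies between constant multiples of $\lambda^{-1/4}$ and $\lambda^{-1/2}$. For even potentials at zero tension we raise the lower bound to $\lambda^{-5/12}$, which excludes the exponents $1/3$ and $2/5$ for the noisy FPU-$\beta$ chain. If in addition the sound velocity is stationary in the temperature, the exponent is exactly $1/2$.
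\end{abstract}

\maketitle

Fourier's law presupposes that the conductivity $\kappa$ is a finite constant of the material. For unpinned chains of Fermi-Pasta-Ulam (FPU) type this is believed to fail, with $\kappa$ growing like a power $N^\delta$ of the length. Fluctuating hydrodynamics predicts $\delta=1/3$ generically, and $\delta=1/2$ for even potentials at zero tension \cite{vb,spohn}. The second value is disputed, since kinetic theory \cite{ls} and simulations of the FPU-$\beta$ chain favor $2/5$ (see \cite{llp} for a recent review).

Basile, Bernardin and Olla \cite{bbo} added to the dynamics a noise conserving energy and momentum. For \emph{harmonic} interactions they computed the current correlation and found $\delta=1/2$ in one dimension. The harmonic model is now known to obey a fractional heat equation, also in contact with heat baths \cite{jko,ko}. For anharmonic, uniformly convex interactions the same authors obtained only upper bounds \cite{bbo2}, and the divergence is stated as an open question in \cite{ber}. The closest result is the bound $\lambda^{-1/4}$ of Bernardin and Gon\c calves \cite{bg}. It concerns one exponential potential, in a model with two conservation laws where the noise acts on all the variables. Hayashi and Olla \cite{ho} treat a noise acting on the momenta alone, in a limit of weak anharmonicity. Doyon's general bounds on superdiffusion \cite{doyon} assume clustering properties of time correlations.

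In this Letter we prove a power law divergence for the one-dimensional model of \cite{bbo} with a fixed anharmonicity of any size. As in \cite{lqsy,bg}, we test the resolvent equation against a quadratic function. Ours is an almost conserved bilinear quantity of the kind used in \cite{prosen,doyon}. Its time derivative contains the nonlinear part of the force, a function of the positions on which the noise does not act. Our task is to control this term. We use the Hamiltonian flow to carry dissipation from momenta to positions, an idea familiar from hypocoercivity (see \cite{lo,ho} for chains), and we do so with explicit correctors.

The state of the chain consists of momenta $p_x$ and stretches $r_x$, with $x$ in the discrete torus of length $N$. The Hamiltonian is $\mathcal H=\sum_x(p_x^2/2+V(r_x))$. Let $\mathcal C$ be the class of smooth functions of finitely many variables that are polynomially bounded together with each derivative. We assume
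\begin{equation}\label{hyp}
V\in\mathcal C,\qquad \liminf_{|r|\to\infty}V''(r)>0 .
\end{equation}
Subscripts denote translates, so that $V'_x=V'(r_x)$. The generator is $L=A+\gamma S$, with $\gamma>0$ and
\[
A=\sum_x\big\{(p_{x+1}-p_x)\partial_{r_x}+(V'_x-V'_{x-1})\partial_{p_x}\big\},\qquad S=\sum_xS_x .
\]
For $S_x$ we take either the diffusion of \cite{bbo},
\[
S_x=\tfrac16\big\{(p_x-p_{x+1})\partial_{p_{x-1}}+(p_{x+1}-p_{x-1})\partial_{p_x}+(p_{x-1}-p_x)\partial_{p_{x+1}}\big\}^2,
\]
or $S_x=\sigma_x-1$, where $\sigma_x$ exchanges $p_x$ and $p_{x+1}$.

The process starts from the product Gibbs measure $\mu\propto\exp\{-(\mathcal H-\tau\sum_x r_x)/T\}$ at temperature $T$ and tension $\tau$, whose expectation is written $\av{\cdot}$. The total Hamiltonian energy current, minus its projection on the conserved momentum, is
\[
J=-\tfrac12\sum_x(V'_x-\tau)(p_x+p_{x+1}).
\]
The current carried by the noise only adds a constant to the conductivity \cite{bbo2}, and we omit it. We study the regularized Green-Kubo integral
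\[
\kappa_N(\lambda)=\frac1{T^2N}\int_0^\infty e^{-\lambda t}\,\mathbb E\big(J(t)J(0)\big)\,dt .
\]
Constants $c,C,\lambda_0>0$ depend only on $V,T,\tau,\gamma$.

\begin{theo}\label{t1}
Under (\ref{hyp}), for $0<\lambda\le\lambda_0$ and every $N\ge1/\lambda$,
\[
c\,\lambda^{-1/4}\le\kappa_N(\lambda)\le C\,\lambda^{-1/2}.
\]
\end{theo}

\begin{theo}\label{t2}
Suppose also that $V$ is even and $\tau=0$. Then, for $0<\lambda\le\lambda_0$ and $N\ge1/\lambda$,
\begin{equation}\label{512}
\kappa_N(\lambda)\ge c\,\lambda^{-5/12}.
\end{equation}
If the sound velocity $c_s=(T/\av{r_0^2})^{1/2}$ satisfies $dc_s/dT=0$ at the given temperature, then
\begin{equation}\label{half}
\frac{c\,\lambda^{-1/2}}{\log(1/\lambda)}\le\kappa_N(\lambda)\le C\lambda^{-1/2}.
\end{equation}
\end{theo}

\begin{coro}\label{cor}
Under (\ref{hyp}), let $\mathcal K_N(t)=(2T^2Nt)^{-1}\,\mathbb E\big(\int_0^tJ(s)\,ds\big)^2$. For large $t$ and $N\ge t^2$ we have $\mathcal K_N(t)\ge c\,t^{1/10}$. Hence the Green-Kubo conductivity $\lim_{t\to\infty}\liminf_{N\to\infty}\mathcal K_N(t)$ is infinite.
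\end{coro}

The new statements are the lower bounds. The upper bound is essentially that of \cite{bbo2}, and it comes out of our proof at no cost.

\medskip
\emph{Resolvent estimates}.
Replace $V$ by $(V-\tau r)/T$, center $r$, and divide $r$ and $p$ by $\sqrt T$. This reduces everything to $T=1$, $\tau=0$, $\av{r}=0$. Then $\av{V'}=\av{VV'}=0$ and $\av{rV'}=1$. Let $e_x=(p_x^2-1)/2+V(r_x)-\av V$. The densities $r,p,e$ obey
\begin{equation}\label{cons}
Ar_x=p_{x+1}-p_x,\qquad Ap_x=V'_x-V'_{x-1},\qquad Ae_x=j_{x-1}-j_x,\qquad j_x=-p_{x+1}V'_x .
\end{equation}
All these densities and currents have mean zero. We set $M=\lceil\lambda^{-1/2}\rceil$. The words ``fixed'', ``bounded'', ``near'' and the sign $\lesssim$ refer to constants independent of $\lambda$, $N$ and the summation indices. For a kernel $F$, $\|F\|$ is the $\ell^2$ norm and $\nabla F$ is the discrete gradient in all the variables.

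Let $\Pi_x$ be the orthogonal projection on $\ker S_x$. It is $(1+\sigma_x)/2$ for the exchange noise. For the diffusion, $S_x$ is half the angular Laplacian on the circles where $(p_{x-1},p_x,p_{x+1})$ has given momentum and energy, and $\Pi_x$ averages over these circles, each of which is preserved by $\sigma_x$. In both cases $-S_x\ge(1-\Pi_x)/2$. Call $X$ \emph{fast} if $\Pi_zX=0$ for some $z$. Functions that are odd under some $\sigma_z$ are fast, and so are functions in the range of some $S_z$.

Let $v=(\lambda-L)^{-1}J$, so that $\kappa=\kappa_N(\lambda)=\av{Jv}/N$, and define
\[
[X]=\av{vX}/\sqrt{1+\kappa}.
\]
The vector fields in $L$ preserve $\mathcal H$, which has compact sublevel sets. Thus $C_c^\infty$ is invariant under the diffusion semigroup and is a core for $L$ in $L^2(\mu)$. It is also a core for the exchange noise, which is a bounded perturbation of $A$. Since $A$ is antisymmetric, $S$ is symmetric and $v$ is translation invariant, we obtain by closure
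\begin{gather}
\lambda\av{v^2}/N+\tfrac\gamma2\av{(v-\Pi_0v)^2}\le\kappa,\label{energy}\\
\av{Ju}/\sqrt{1+\kappa}=\lambda[u]-\gamma[Su]+[Au],\qquad u\in\mathcal C.\label{weak}
\end{gather}
The functional $[\,\cdot\,]$ is translation invariant. The reflection $\rho:(r_x,p_x)\mapsto(r_{-x},-p_{1-x})$ preserves $L$ and $\mu$ and reverses $J$, so $[X\circ\rho]=-[X]$.

Fix $n\ge0$ and put $x_0=0$. A collection of functions $X_\bx$, indexed by a set of tuples $\bx=(x_1,\dots,x_n)$, is called a \emph{family} if it has two properties.
\begin{itemize}
\item Each $X_\bx$ is a sum of boundedly many products of boundedly many translates of fixed functions in $\mathcal C$, every factor being located near one of $x_0,\dots,x_n$.
\item For each $i=0,\dots,n$, integrating $X_\bx$ over the variables near $x_i$ gives zero.
\end{itemize}
The basic example is a product of mean zero functions of disjoint sets of variables, placed at $x_0,\dots,x_n$. We use the next lemma together with the Cauchy-Schwarz inequality, usually without saying so.

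\begin{lemma}\label{l1}
For any family:
(i) $\sum_\bx[X_\bx]^2\lesssim1/\lambda$;
(ii) $\sum_\bx[X_\bx]^2\lesssim1$ if every $X_\bx$ is fast;
(iii) $\sum_\bx[AX_\bx]^2\lesssim1$.
\end{lemma}

\pf Let $X_{\bx,z}$ be the translate of $X_\bx$ by $z$. It is orthogonal to $X_{\bx',z'}$ unless each point $z'+x_i'$ is near one of the points $z+x_k$. So each row of the Gram matrix has boundedly many nonzero entries, all bounded. It follows that
\[
\sum_{\bx,z}\av{wX_{\bx,z}}^2\lesssim\av{w^2}\qquad\text{for all }w\in L^2(\mu).
\]
Taking $w=v$ and using (\ref{energy}) gives (i). For (ii), take $w=v-\Pi_0v$ and keep, for each $\bx$, one translate annihilated by $\Pi_0$.

For (iii) we use (\ref{weak}). The number $\av{JX_\bx}$ is bounded, and it vanishes unless all the $x_i$ are near $0$. The term $\lambda[X_\bx]$ is covered by (i). Finally, $SX_\bx$ is a sum of boundedly many fast terms $S_zX_\bx$. These form families because $S_z$ is local and preserves $\mu$, so (ii) applies.\eop

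\begin{lemma}\label{l2}
Let $U=\sum_\bx F(\bx)\,\xi^0_0\xi^1_{x_1}\cdots\xi^n_{x_n}$ with $\xi^i\in\{r,p,e\}$. If the monomials with $\bx$ near the support of $F$ form a family, then $|[SU]|\lesssim\|\nabla F\|$.
\end{lemma}

\pf Let $x_0$ vary and put $\tilde F(x_0,\dots,x_n)=F(x_1-x_0,\dots,x_n-x_0)$. By translation invariance,
$[SU]=\sum\tilde F\,[S_0(\xi^0_{x_0}\cdots\xi^n_{x_n})]$.
Let $\pi$ replace every coordinate equal to $\pm1$ by $0$. The operator $S_0$ conserves the sum of each density over $\{-1,0,1\}$, so it annihilates the polynomial with kernel $\tilde F\circ\pi$. We may therefore replace $\tilde F$ by $\tilde F-\tilde F\circ\pi$, which is a sum of boundedly many nearby differences of $F$. Only tuples meeting $\{-1,0,1\}$ contribute, at most $3(n+1)$ in each translation class. Lemma \ref{l1}(ii) concludes.\eop

\emph{General potentials}.
Let $\partial^*a=V'a-a'$, the adjoint of $d/dr$. If $k(r)\in\mathcal C$ has mean zero, the equation $\partial^*a=k$ is solved by
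\begin{equation}\label{ode}
a(r)=\int_0^{\infty}k(r+s)e^{V(r)-V(r+s)}ds=-\int_{-\infty}^0k(r+s)e^{V(r)-V(r+s)}ds .
\end{equation}
Use the first form for $r\ge0$ and the second for $r\le0$. By (\ref{hyp}) the exponent is then at most $C|s|-cs^2$, and differentiation under the integral shows that $a\in\mathcal C$. Integration by parts gives
\begin{equation}\label{means}
\av a=\av{rk},\qquad\av{a'}=\av{V'a}=\av{Vk}.
\end{equation}

We split the force as
\[
V'_x=\phi_x+h_x,\qquad\phi_x=c_1r_x+c_2e_x,
\]
where $\phi_x$ is its orthogonal projection on the span of $r_x$ and $e_x$. Since $\av{rV'}=1$, we have $\phi\neq0$ and $c_1=\av{V'\phi}=\av{\phi^2}>0$. The next lemma is the main estimate. It improves the factor $M^2$ of Lemma \ref{l1}(i) to $M$, for the nonlinear currents $h$ and $j$ multiplied by slowly varying densities.

\begin{lemma}\label{l3}
Let $\Phi=\sum_\bx F(\bx)\,\xi^1_{x_1}\cdots\xi^n_{x_n}$ with $0\le n\le2$ and $\xi^i\in\{r,p,e\}$. Suppose that on the support of $F$ the points $0,x_1,\dots,x_n$ are at mutual distances at least $10$, and that no $x_i$ lies in $[0,2M]$. Then
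\[
[h_0\Phi]^2+[j_0\Phi]^2\lesssim M\|F\|^2+M^3\|\nabla F\|^2 .
\]
The same holds with $[-2M,0]$ in place of $[0,2M]$.
\end{lemma}

\pf Let $b=b(r_0,p_0)$ and $m(p)$ be fixed mean zero functions in $\mathcal C$. We average over a block, as in \cite{gj}:
\[
b\,m(p_1)=\frac1M\sum_{z=1}^Mb\,m(p_z)+\sum_{z=1}^{M-1}\Big(1-\frac zM\Big)\,b\,\big(m(p_z)-m(p_{z+1})\big).
\]
Multiply by $\Phi$, and apply Lemma \ref{l1}(i) to the first sum and Lemma \ref{l1}(ii) to the second. This gives
\begin{equation}\label{block}
[b\,m(p_1)\Phi]^2\lesssim\big((\lambda M)^{-1}+M\big)\|F\|^2\lesssim M\|F\|^2,
\end{equation}
which contains the bound for $j_0$.

Next write $h_0=k(r_0)-\frac{c_2}2(p_0^2-1)$, where $\av k=0$. Orthogonality of $h_0$ to $r_0$ and $e_0$ means that $\av{rk}=0$ and $\av{Vk}=c_2/2$. Solve $\partial^*a=k$. By (\ref{means}), $\av a=0$ and $\av{a'}=c_2/2$. Define the corrector
\[
u=a_0\sum_{z=1}^Mw_zp_z,\qquad w_z=1-\frac{z-1}M .
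\]
Since $A\sum_z w_zp_z=-V'_0+M^{-1}\sum_{z=1}^MV'_z$, we find
\begin{equation}\label{key}
\begin{split}
h_0+Au={}&\frac1M\sum_{z=1}^Ma_0V'_z+\big(a_0'-\av{a'}\big)(p_1^2-1)-a_0'p_0\,p_1\\
&+\frac{c_2}2(p_1^2-p_0^2)+a_0'(p_1-p_0)\sum_{z=2}^Mw_zp_z .
\end{split}
\end{equation}
Multiply by $\Phi$ and apply $[\,\cdot\,]$. Each of the five terms on the right has square $\lesssim M\|F\|^2$. For the first this is Lemma \ref{l1}(i), because $\av a=0$. The second and third are cases of (\ref{block}). The last two are odd under $\sigma_0$, and Lemma \ref{l1}(ii) applies.

On the left, $[(Au)\Phi]=[A(u\Phi)]-[uA\Phi]$. Lemma \ref{l1}(iii) gives $[A(u\Phi)]^2\lesssim M\|F\|^2$. By (\ref{cons}) and summation by parts, $A\Phi$ is a sum of expressions like $\Phi$, with $F$ replaced by a difference of $F$ and one density replaced by its current. Hence $[uA\Phi]^2\lesssim M\|\nabla F\|^2/\lambda$ by Lemma \ref{l1}(i). This proves the bound for $h_0$.

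We used only that each $\xi^i$ is a local conserved density, with density and current of mean zero. The reflection $\rho$ preserves this property. Since $h_0\circ\rho-h_0$ and $j_0\circ\rho+j_0$ are odd under $\sigma_0$, the last assertion follows by reflection.\eop

\noindent\emph{Proof of Theorem \ref{t1}}.
We have $\kappa/\sqrt{1+\kappa}=[j_0]+\frac12[V_0'(p_1-p_0)]$. Lemma \ref{l3} with $n=0$ and Lemma \ref{l1}(ii) give $\kappa\lesssim M$.

For the lower bound, fix a smooth even function $\omega$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For an integer $\ell$ with $3M\le\ell\le N/10$, put
\[
g(y)=\omega\Big(\frac{y+1/2}\ell\Big),\qquad G(y)=g(y)-g(y-1),\qquad f=p_0\sum_yg(y)\phi_y .
\]
The kernel $G$ is odd and supported in $\ell\le|y|\le2\ell$, and $|\nabla^iG|\lesssim\ell^{-1-i}$ for $i=0,1,2$.

Only $y=0$ and $y=-1$ contribute to $\av{Jf}$, and $\av{Jf}=-c_1$. Lemmas \ref{l1} and \ref{l2} give $\lambda^2[f]^2\lesssim\lambda\ell$ and $[Sf]^2\lesssim1/\ell\le\lambda\ell$. So (\ref{weak}) yields
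\begin{equation}\label{master}
(1+\kappa)^{-1}\lesssim\lambda\ell+[Af]^2 .
\end{equation}
By (\ref{cons}), translation invariance and summation by parts,
\begin{equation}\label{Af}
\begin{split}
[Af]&=\sum_yG(y)\big([V'_0\phi_y]-c_1[p_0p_y]+c_2[p_0j_{y-1}]\big)\\
&=\sum_yG(y)\big([h_0\phi_y]+c_2[j_0p_{1-y}]\big).
\end{split}
\end{equation}
The second equality holds because $[\phi_0\phi_y]$ and $[p_0p_y]$ are even in $y$, while $G$ is odd. Lemma \ref{l3} now gives $[Af]^2\lesssim M/\ell$. With $\ell=\lceil\lambda^{-3/4}\rceil$, (\ref{master}) becomes $(1+\kappa)^{-1}\lesssim\lambda^{1/4}$.\eop

\noindent\emph{Proof of Corollary \ref{cor}}.
Let $\nu$ be the spectral measure of the stationary process $J(t)/\sqrt N$, and put $B(s)=s\mathcal K_N(s)$. Then
\[
B(s)=\int\frac{1-\cos us}{u^2}\,\nu(du),\qquad
\kappa_N(\lambda)=\int\frac{\lambda\,\nu(du)}{\lambda^2+u^2}=\lambda^2\int_0^\infty e^{-\lambda s}B(s)\,ds .
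\]
For $s\le t$, comparing the integrands gives $B(s)\le3t\,\kappa_N(1/t)\le Ct^{3/2}$. Since $\sqrt B$ is subadditive, $B(s)\le2(s/t)^2B(t)+Ct^{3/2}$ for every $s$. Therefore
\[
c\lambda^{-1/4}\le\frac{4\mathcal K_N(t)}{\lambda t}+C\lambda t^{3/2}.
\]
The choice $\lambda=\epsilon t^{-6/5}$, with $\epsilon$ small and fixed, proves the claim.\eop

\emph{Even potentials}.
From now on $V$ is even. Then $c_2=0$ and $h=V'-c_1r$ is an odd function of $r$ alone. By (\ref{Af}) and the reflection $\rho$,
\begin{equation}\label{AfR}
[Af]=2[h_0R],\qquad R=\sum_{y>0}G(y)r_y .
\end{equation}
We redefine $G$ to be zero for $y\le0$, and put $\Lambda=\log(1/\lambda)$. We first reduce $h_0$, at a logarithmic cost, to a product of an energy and a force. We then use the fact that sound moves away from an energy fluctuation.

For a function $Z$ on $\{0,\dots,M\}^2$ we have the standard inequality
\begin{equation}\label{trace}
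Z(0,0)^2\lesssim\Lambda\,\big(\lambda\|Z\|^2+\|\nabla Z\|^2\big).
\end{equation}
It follows by expanding $Z$ in the cosine basis, since $\sum_{q\in\{0,\dots,M\}^2}(1+|q|^2)^{-1}\lesssim\Lambda$. Define
\[
D=\partial_{r_0}-\partial_{r_1},\qquad D^*=V_0'-V_1'-D,\qquad\theta_z=\tfrac12(p_{z+1}-p_z)^2-1 .
\]
Note that $\theta_z-\theta_{z+1}$ is a sum of two functions of $p_z,p_{z+1},p_{z+2}$, one odd under $\sigma_z$ and one odd under $\sigma_{z+1}$. Part (b) of the next lemma says that, up to a logarithm, we may argue as if the noise also exchanged stretches.

\begin{lemma}\label{l4}
Let $k_1,\dots,k_n\in\mathcal C$ be fixed and of mean zero. Put $\Psi_\bx=\prod_ik_i(r_{x_i})$, where the $x_i$ range over distinct sites outside $\{0,1\}$.

(a) For fixed $a(r_0,r_1)\in\mathcal C$, we have $\sum_\bx[(D^*a-\theta_0Da)\Psi_\bx]^2\lesssim1$.

(b) For fixed antisymmetric $\psi(r_0,r_1)\in\mathcal C$, we have $\sum_\bx[\psi\Psi_\bx]^2\lesssim\Lambda$.
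\end{lemma}

\pf We prove (a) with an extra factor $\Theta$. Either $\Theta=1$, or $\Theta=\theta_z$ for a fixed $z\ge3$, in which case the $x_i$ must also avoid $z-1,z,z+1$. Apply Lemma \ref{l1}(iii) to the family $p_1a\,\Theta\Psi_\bx$. When $A$ falls on $k_i(r_{x_i})$ the resulting term is odd under $\sigma_{x_i}$. When it falls on $\theta_z$ the term is odd under $\sigma_z$, because
$A\theta_z=(p_{z+1}-p_z)(V'_{z+1}-2V'_z+V'_{z-1})$.
Lemma \ref{l1}(ii) bounds these terms. The remaining one contains
\[
A(p_1a)=-D^*a+\Big(\theta_0+\frac{p_1^2-p_0^2}2\Big)\partial_{r_0}a-\Big(\theta_1+\frac{p_1^2-p_2^2}2\Big)\partial_{r_1}a .
\]
This equals $-D^*a+\theta_0Da$ plus terms odd under $\sigma_0$ or $\sigma_1$, which proves (a).

For (b), the equation $D^*a=\psi$ is solved by
\[
a(r_0,r_1)=\int_0^\infty\psi(r_0+s,r_1-s)\,e^{V(r_0)+V(r_1)-V(r_0+s)-V(r_1-s)}\,ds .
\]
The integral over the whole line vanishes by antisymmetry, so $a$ is symmetric. For $r_0\ge r_1$ the exponent is at most $Cs-cs^2$, so $a\in\mathcal C$. Since $Da$ is antisymmetric, we can repeat the construction and write $Da=D^*\tilde a$. The function $\tilde\psi=D\tilde a$ is antisymmetric, hence of mean zero.

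For each $\bx$, some $z\in\{3,6,\dots,3n+3\}$ has no $x_i$ among $z-1,z,z+1$. Split the sum according to such a $z$. We make the successive replacements
\[
\psi\ \to\ \theta_0Da\ \to\ \theta_zDa\ \to\ \theta_0\theta_z\tilde\psi .
\]
They are justified by (a), by Lemma \ref{l1}(ii), and by (a) with $\Theta=\theta_z$, each with an error of bounded square sum. Finally set $Z_\bx(s,t)=[\theta_{-s}\theta_{z+t}\tilde\psi\Psi_\bx]$ for $0\le s,t\le M$. Lemma \ref{l1}(i) and (ii) give $\sum_\bx(\lambda\|Z_\bx\|^2+\|\nabla Z_\bx\|^2)\lesssim1$, and (\ref{trace}) proves (b).\eop

For fixed local functions, write $\varphi\simeq\tilde\varphi$ if $[(\varphi-\tilde\varphi)R]^2\lesssim\Lambda^2/\ell$ uniformly in $3M\le\ell\le N/10$.

\begin{lemma}\label{l5}
Let $\zeta=e_{-3}V_0'+j_{-3}p_1$ and $\alpha=2\,d\log c_s/d\log T$. Then
$h_0\simeq\alpha\,\theta_0V_0'$ and $\zeta\simeq\av{e_0^2}\,\theta_0V_0'$.
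\end{lemma}

\pf Call a mean zero function in $\mathcal C$ of a single stretch a \emph{mark}. The marks in a product are always at distinct sites. Recall that $\|G\|^2\lesssim1/\ell$. We establish three rules.

1. A mean zero local function is equivalent to its fixed translates, by Lemma \ref{l1}(i) and $\|\nabla G\|^2/\lambda\lesssim1/\ell$. Fast local functions are $\simeq0$. In particular, the position of a single factor $\theta_z$ multiplying a function of the stretches does not matter, and we write $\theta$.

2. By Lemma \ref{l4}, $D^*a\simeq\theta Da$, and $\psi\simeq0$ for antisymmetric $\psi$. These relations may be multiplied by marks at other sites. Taking $a=a(r_0)$, and then $a=(r_0-r_1)/2$, we get
\begin{equation}\label{rules}
(\partial^*a)_0\simeq a_0V_1'+\theta a_0',\qquad
\theta\simeq\chi_0:=\tfrac12\big\{(r_0V_0'-1)+(r_1V_1'-1)-r_0V_1'-r_1V_0'\big\}.
\end{equation}
Each term of $\chi_0$ is a product of one or two marks.

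3. A product of three or more marks is $\simeq0$. To see this, move its leftmost mark $s$ steps to the left and its rightmost mark $t$ steps to the right, with $0\le s,t\le M$. Multiply by $r_y$, $\ell\le y\le2\ell$, and let $Z_y(s,t)$ be the value of $[\,\cdot\,]$ on the result. Lemma \ref{l1}(i) gives $\lambda\sum_y\|Z_y\|^2\lesssim1$, and Lemma \ref{l4}(b) gives $\sum_y\|\nabla Z_y\|^2\lesssim\Lambda$. By (\ref{trace}), $\sum_yZ_y(0,0)^2\lesssim\Lambda^2$, as required. Replacing $\theta$ by a translate of $\chi_0$, we see that $\theta$ times two or more marks is also $\simeq0$. Finally, a mark times $p_xp_z$, $x<z$, is $\simeq0$: move the two momenta apart in the same way and use Lemma \ref{l1}(ii).

Now let $k$ be an odd mark. By (\ref{ode}) and (\ref{means}), $k=\av{rk}V'+\partial^*b$ with $b$ even and of mean zero. Both $b$ and $b'$ are marks, so
$\theta(\partial^*b)_0\simeq\chi_2(\partial^*b)_0\simeq\chi_2(b_0V_1'+\theta b_0')\simeq0$. Hence
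\begin{equation}\label{odd}
\theta k_0\simeq\av{rk}\,\theta V_0'\qquad(k\text{ odd}).
\end{equation}
If $k$ is an even mark, then $k=\partial^*b$ with $b$ odd. For fixed $x\ne0,1$ we get
$k_0V_x'\simeq b_0V_1'V_x'+\theta b_0'V_x'\simeq\av{b'}\theta V_x'$. Also $k_0V_1'\simeq k_0V_2'$ by rule 2. Thus, by (\ref{means}),
\begin{equation}\label{even}
k_0V_x'\simeq\av{Vk}\,\theta V_0'\qquad(k\text{ even},\ x\ne0).
\end{equation}

We have $h=\partial^*a$ with $a$ an even mark. By (\ref{rules})--(\ref{even}), $h_0$ is equivalent to $\theta V_0'$ times
\[
\av{Va}+\av{ra'}=\av{(rV)'a}=\av{rVh}=1-\frac{{\rm Cov}(r^2,V)}{\av{r^2}}=\alpha .
\]
For $\zeta$, rule 3 gives $j_{-3}p_1\simeq0$. The identity $p_z^2-1=\theta_z+\frac12(p_z^2-p_{z+1}^2)+p_zp_{z+1}$ and (\ref{even}) give $e_{-3}V_0'\simeq(\frac12+{\rm Var}\,V)\,\theta V_0'$. The coefficient is $\av{e_0^2}$.\eop

\noindent\emph{Proof of Theorem \ref{t2}}.
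If $\alpha=0$, then (\ref{master}), (\ref{AfR}) and Lemma \ref{l5} give $(1+\kappa)^{-1}\lesssim\lambda\ell+\Lambda^2/\ell$. The choice $\ell=\lceil\Lambda M\rceil$ proves (\ref{half}).

For general $\alpha$ take
\[
\ell=\lceil\lambda^{-7/12}\rceil,\qquad K=\lambda^{-5/6},\qquad\text{so that}\quad M\ll\ell\ll K\ll N .
\]
By the same three statements, (\ref{512}) follows once we show that
\begin{equation}\label{goal}
[\zeta R]^2\lesssim\lambda^{5/12}.
\end{equation}
We use a corrector that follows the sound rays up to distance $K$:
\begin{gather*}
U=e_{-3}\sum_{x,y}\big\{P(x,y)\,p_xr_y+Q(x,y)\,r_xp_y\big\},\\
P(x,y)=\omega(x/K)\times\begin{cases}G(y+1-x),&x\ge1,\\-G(y+x),&x\le0,\end{cases}
\qquad Q(x,y)=\omega(x/K)\,G(y-|x|).
\end{gather*}
The kernels are $O(1/\ell)$ and are supported on $O(K\ell)$ points, all with $y-|x|\ge\ell-1$. Their differences are $O(\ell^{-2})$, apart from the jump $P(1,y)-P(0,y)=2G(y)$.

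In every cubic monomial in this proof, the factor at $y$ is isolated and has mean zero. The other two factors have mean zero, and so does their product, which is odd under $(r,p)\mapsto(-r,-p)$. Hence the monomials form families. Also $\av{JU}=0$, since no term of $J$ meets both $y$ and one of the other two points. By (\ref{weak}) and Lemmas \ref{l1} and \ref{l2},
\begin{equation}\label{AU}
[AU]^2\lesssim\frac{\lambda K}\ell+\frac1\ell+\frac K{\ell^3}\lesssim\lambda^{7/12}.
\end{equation}
On the other hand, (\ref{cons}), summation by parts and translation invariance give
\[
[AU]=-2[\zeta R]+E_1+E_2,
\]
where
\begin{align*}
E_1&=\sum_{x,y}\big\{c_1(F_1+F_2)[e_{-3}r_xr_y]+F_3[e_{-3}p_xp_y]\big\},\\
E_2&=\sum_{x,y}\big\{F_1[e_{-3}h_xr_y]+F_2[e_{-3}r_xh_y]+F_4[j_{-3}p_xr_y]+F_5[j_{-3}r_xp_y]\big\},
\end{align*}
and the kernels are
\begin{align*}
F_1&=P(x,y)-P(x+1,y)+2\delta_{x,0}G(y),\\
F_2&=Q(x,y)-Q(x,y+1),\\
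F_3&=P(x,y-1)-P(x,y)+Q(x-1,y)-Q(x,y),\\
F_4&=P(x-1,y-1)-P(x,y)+2\delta_{x,1}G(y),\\
F_5&=Q(x-1,y-1)-Q(x,y).
\end{align*}

Without the cutoff $\omega(x/K)$, substitution gives exactly $F_3=0$ and $F_1+F_2=\delta_{x,0}(G(y)-G(y+1))$. The cutoff adds $O(1/(K\ell))$ at $O(K\ell)$ points. By Lemma \ref{l1}(i),
\begin{equation}\label{E1}
E_1^2\lesssim\frac1\lambda\Big(\frac1{K\ell}+\frac1{\ell^3}\Big)\lesssim\lambda^{5/12}.
\end{equation}

In $E_2$ each kernel $F_i$ is $O(\ell^{-2})$, and its gradient is $O(\ell^{-3})$ for $|x|\ge3$. Split it into a near part $\omega(x/\sqrt M)F_i$ and two far parts, supported in $x>\sqrt M$ and in $x<-\sqrt M$. By Lemma \ref{l1}(i), the squared contribution of the near part is $\lesssim\lambda^{-1}M^{1/2}\ell^{-3}$. A far part $F$ satisfies
\[
\|F\|^2\lesssim K\ell^{-3},\qquad\|\nabla F\|^2\lesssim K\ell^{-5}+M^{-1/2}\ell^{-3}.
\]
On its support the factor $h$ or $j$ has a free interval of length $2M$ on one side. For $h_y$ this is the right side. For $h_x$ it is the side away from the origin, because $y-|x|\ge\ell-2>2M$. For $j_{-3}$ it is the side away from $x$. We translate this factor to the origin and apply Lemma \ref{l3}. Altogether,
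\begin{equation}\label{E2}
E_2^2\lesssim\frac{MK+M^{5/2}}{\ell^3}\lesssim\lambda^{5/12}.
\end{equation}
Estimates (\ref{AU})--(\ref{E2}) prove (\ref{goal}).\eop

\emph{Discussion}.
The one-dimensional anomaly found in \cite{bbo} does not depend on the harmonic approximation. Choosing $\lambda=1/N$, the analogue of the transit time cutoff used there, gives $cN^{1/4}\le\kappa_N\le CN^{1/2}$ for every FPU chain, double wells included. No condition on the nonlinearity is needed, because the identity $\av{rV'}=1$ makes the sound velocity positive. For coupled rotors, where normal conduction is expected, the stretch is an angle and this identity is lost.

For the noisy FPU-$\beta$ chain at zero tension, Theorem \ref{t2} confines the Green-Kubo exponent to $[5/12,1/2]$. Of the three proposed values $1/3$, $2/5$ and $1/2$, only the last remains possible. If the deterministic chain has exponent $2/5$, as argued in \cite{llp}, then an arbitrarily weak conservative noise changes it. Our constants depend on $\gamma$, and we claim nothing at $\gamma=0$.

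The condition for (\ref{half}) is met by some anharmonic chains. For the uniformly convex potential $V=r^2/2-r^4/4+r^6/6$, we have $c_s^2=1-3T+O(T^2)$ as $T\to0$, while $c_s\to\infty$ as $T\to\infty$. So $c_s$ has a minimum at a positive temperature, and there the exponent equals $1/2$.

Heuristically, $f$ is the energy current carried by sound waves longer than $\ell$. These contribute about $1/\ell$ to the current correlation for as long as they survive. Lemma \ref{l3} bounds their effective viscosity by $\lambda^{-1/2}$, and the proof of (\ref{512}) lowers this bound to $\lambda^{-1/6}$. In the even case, the only effect not controlled up to logarithms is the scattering of sound by temperature fluctuations, whose amplitude is $\alpha$. The exact exponents in general, the anharmonic lattice in two dimensions, and the anharmonic chain between heat baths are not settled here.

\end{document}
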